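\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Sk}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\oK}{\mathbb{K}}
\newcommand{\oC}{\mathbb{C}}
\newcommand{\oZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Dfn}[Thm]{Definition}

\title{Arc-towers and essential tori in Kauffman bracket skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Kauffman bracket skein module of a $3$-manifold is spanned over $\oZ[A^{\pm1}]$ by framed links, subject to the local relations of the Temperley--Lieb algebras. Detcherry, Kalfagianni and Sikora conjectured that for a closed manifold it is finitely generated exactly when the manifold is irreducible and non-Haken.

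We prove that a closed manifold containing an incompressible torus never has a finitely generated skein module, even when no character variety detects the torus. It follows that the conjecture holds for all closed oriented non-hyperbolic $3$-manifolds.

The proof uses a version for the torus of the arc-tower of affine Temperley--Lieb algebras. With it we glue quantizations of the geometric structures of the JSJ pieces, although the structures themselves do not fit together. The result is a linear functional on the skein module whose values have poles of unbounded order at $A=-1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R=\oZ[A^{\pm1}]$ and let $M$ be a compact oriented $3$-manifold. Przytycki and Turaev attached to $M$ its \textit{skein module} $\Sk(M)$, the $R$-module spanned by framed links in $M$ modulo the Kauffman bracket relations, see~\cite{Pr}. The same relations give the Temperley--Lieb (TL) algebras in a thickened disk and the affine TL algebras in a thickened annulus. At $A=-1$ the skein module becomes the ring of $\SL_2$-characters of $\pi_1M$~\cite{Bu1,PS}.

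Curves of characters produce essential surfaces, by the theory of Culler and Shalen. It has therefore long been expected that the structure of $\Sk(M)$ reflects the essential surfaces in $M$, see Przytycki's Problem~1.92 in~\cite{Ki}. Detcherry, Kalfagianni and Sikora gave this expectation the following form~\cite{DKS2}, see also~\cite[Sec.~1]{BD}:
\begin{equation}\tag{$*$}\label{conj}
\begin{gathered}
\text{for closed $M$, the $R$-module $\Sk(M)$ is finitely generated}\\
\text{if and only if $M$ is irreducible and non-Haken.}
\end{gathered}
\end{equation}
Bullock had proved this for integral surgeries on a trefoil~\cite{Bu2}. It is proved in~\cite{DKS2} for all Seifert manifolds, and finite generation is established in~\cite{DKS1} for several families of Dehn fillings.

For a manifold with an essential surface, two situations can occur: (i) there are infinitely many characters over some field, or (ii) there are finitely many over every field. In situation (i), a specialization of $\Sk(M)$ is infinite-dimensional, so finite generation fails. Large families of characters are also a main source of torsion in skein modules~\cite{BD,Four}. Situation (ii) does occur, already for tori: Motegi found toroidal manifolds all of whose $\SL_2(\oC)$-representations are abelian~\cite{Mo}, and there are essential tori that are undetected in every characteristic~\cite{GMT}. For such manifolds~\eqref{conj} predicts that the skein module detects a surface which its classical limit misses.

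We prove this prediction for tori. Our main result, Thm.~\ref{thm:main}, says that \textit{the skein module of a closed oriented $3$-manifold containing an incompressible torus is not finitely generated.} Together with geometrization and the Seifert case, this settles~\eqref{conj} for every non-hyperbolic manifold (Cor.~\ref{cor:nonhyp}). We do not settle the hyperbolic case.

Our starting point is the work of Gainutdinov and Saleur~\cite{GS}. They arrange the affine TL algebras on $N$ sites into an \textit{arc-tower}, in which the passage from $N-2$ to $N$ is governed by the ideal generated by an arc. The quotient by this ideal is spanned by powers of the translation. They also embed products of small affine TL algebras into a large one, by passing strands over and under each other. On a torus there are two translations, and these embeddings show that they are compatible modulo arcs only if $A^{2N}=1$. Consequently a link can be removed from a separating torus at the price of dividing by the elements $A^{2N}-1$. A functional defined on links that avoid the torus, and compatible with pushing curves across it, then extends to all links, possibly with poles.

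We apply this to the JSJ decomposition. Every piece carries a geometric character, which we quantize near $A=-1$. On a torus between two pieces the two holonomies have the same traces, but they are not conjugate, because the cusp shapes differ. The difference of the cusp shapes has two effects. It prevents the holonomies from gluing to a representation of $\pi_1M$, and it makes the pairing of their quantizations non-degenerate. We obtain a functional on $\Sk(M)$ that is not supported on the characters of $M$, and this forces poles of unbounded order.

Several ingredients come from earlier work. The two-strand relation on a torus goes back to Przytycki's construction of torsion~\cite{Pr}, and the skein category of the torus at generic $A$ is described in~\cite{GJV}. Treating a Heegaard splitting as a tensor product of deformation quantization modules is the method of~\cite{GJS}. The passage from the skein module of a knot exterior to a module over the quantum torus is due to Berest and Samuelson~\cite{BS}, whose computation for the trefoil is a model for Sec.~\ref{sec:Seifert}. Our states are algebraic versions of the perturbative wave functions of complex Chern--Simons theory~\cite{DGLZ}.

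Section~\ref{sec:tower} introduces the arc-tower of a torus and the notion of a state. States are constructed for hyperbolic pieces in Sec.~\ref{sec:hyp} and for Seifert pieces in Sec.~\ref{sec:Seifert}. They are glued in Sec.~\ref{sec:fusion}, which ends with the main theorem. Section~\ref{sec:outlook} discusses further consequences, and Appendix~\ref{app} contains an example.

\medskip
\noindent\textbf{Conventions:}
Manifolds are compact, connected and oriented. We put $\cO=\oC[[\hbar]]$ and $\oK=\oC((\hbar))$, regarded as $R$-algebras by $A=-e^{\hbar}$, and write $\Sk_\cO$, $\Sk_\oK$ for skein modules with these coefficients. The $\SL_2(\oC)$-character scheme of $Y$ is $\cX(Y)$. By~\cite{Bu1,PS},
\[
\Sk_\cO(Y)/\hbar\cong\oC[\cX(Y)],\qquad K_1\cup\dots\cup K_r\mapsto\textstyle\prod_j(-\tr K_j).
\]
For a framed link $K=K_1\cup\dots\cup K_r$ and a polynomial $f$ in $r$ variables, $f(K)$ is the skein obtained by reading powers as parallel copies.

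\section{The arc-tower of a torus}\label{sec:tower}

\subsection{The ideal of arcs}
Let $T=\mathbb{R}^2/\oZ^2$. Mark $N$ points on a short diagonal segment, framed by a constant vector field. Framed tangles in $T\times[0,1]$ between such configurations, modulo the Kauffman relations, form an $R$-linear category. Let $\sA_N$ be the endomorphism algebra of $N$ points. A horizontal and a vertical annulus around the marked points give two homomorphisms from the affine TL algebra to $\sA_N$.

Let $I_N\subset\sA_N$ be the ideal spanned by the tangles that factor through $N-2$ points. If the loop value is inverted, $\sA_{N-2}$ is an idempotent subalgebra of $\sA_N$ and $I_N$ is generated by the idempotent, as in~\cite[Sec.~6]{GS}.

\begin{Prop}\label{prop:arcs}
For $N\geq2$ we have $(A^{2N}-1)\cdot1\in I_N$.
\end{Prop}
\begin{proof}
Let $g_i$ be the standard half-twists. Let $x_i$ and $y_i$ be the braids that carry the $i$th point once around $T$, horizontally and vertically. Up to conventions on crossings, each of these two families is the image of the $N$ one-site translations under the iterated embedding of~\cite[Sec.~3]{GS}. We use three standard facts about the braid group of the torus:
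\begin{itemize}
\item[(a)] $x_{i+1}=g_i^{\pm1}x_ig_i^{\pm1}$;
\item[(b)] the commutator of $x_2$ and $y_1$ is conjugate to $g_1^{\pm2}$, because the two paths cross once;
\item[(c)] $x_1\cdots x_N$ is central, because it is a rigid translation of $T$.
\end{itemize}
Modulo $I_N$, every $g_i$ is the scalar $A$. By (a), every $x_i$ is then a power of $A$ times $x_1$. By (b) we get $x_1y_1=A^{\pm2}y_1x_1$, and by (c) the element $x_1^N$ commutes with $y_1$. Since $x_1$ and $y_1$ are invertible, $A^{2N}=1$ in $\sA_N/I_N$.
\end{proof}

\begin{Cor}\label{cor:glue}
Let a family of disjoint separating tori cut a manifold $Z$ into pieces $Y$. Then $\Sk_\oK(Z)$ is the quotient of $\bigotimes_Y\Sk_\oK(Y)$ obtained by identifying, for each torus, the actions of $\sA_0$ on its two sides.
\end{Cor}
\begin{proof}
By induction it suffices to treat one torus, with sides $Y^\pm$. Let $\Sk_\oK(Y^\pm,N)$ be the skein modules of tangles with $N$ ends on the torus; they vanish for odd $N$. The gluing theorem for skein modules~\cite[Sec.~2]{GJS} says that $\Sk_\oK(Z)$ is the quotient of
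$\bigoplus_N\Sk_\oK(Y^+,N)\otimes\Sk_\oK(Y^-,N)$
by the relations $at\otimes b=a\otimes tb$, where $t$ runs over tangles in $T\times[0,1]$.

The elements $A^{2N}-1$ are invertible in $\oK$. By Prop.~\ref{prop:arcs} and induction, the identity of $\sA_N\otimes\oK$ for even $N$ is therefore a sum $\sum_jt_jt_j'$ of morphisms factoring through zero points. The rule $a\otimes b\mapsto\sum_jat_j\otimes t'_jb$ respects the relations and is inverse to the natural map $\Sk_\oK(Y^+)\otimes_{\sA_0}\Sk_\oK(Y^-)\to\Sk_\oK(Z)$.
\end{proof}

\subsection{The quantum torus}
Let $T$ be a boundary torus of $Y$. The \textit{quantum torus} $\cT$ has an $\cO$-basis $e_v$, $v\in H_1(T;\oZ)$, with
\[
e_ve_w=A^{v\cdot w}e_{v+w}.
\]
Frohman and Gelca~\cite{FG} identify $\sA_0\otimes\cO$ with the invariants of the involution $e_v\mapsto e_{-v}$. The simple curve of primitive class $v$ corresponds to $e_v+e_{-v}$. We choose the sign of the intersection form so that $\Sk_\cO(Y)$ is a left module. For a solid torus $V$ with meridian $m$ and longitude $l$, the module $\Sk_\cO(V)$ is generated by the empty link, and there is an $\sA_0$-linear map
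\begin{equation}\label{eq:solid}
\Sk_\cO(V)\longrightarrow\cT/\cT(e_m+1),\qquad\emptyset\mapsto e_l-e_{-l},
\end{equation}
see~\cite{FG,BS}.

The two sides of a torus give opposite algebras $\cT^+$ and $\cT^-$. On a tensor product of modules over them, the operators
\[
D_v=e_v\otimes e_{-v}
\]
therefore form an action of the abelian group $H_1(T;\oZ)$. A functional invariant under all $D_v$ identifies $e_v\otimes1$ with $1\otimes e_v$. In particular it identifies the two actions of $\sA_0$, as required in Cor.~\ref{cor:glue}.

\subsection{States}
Fix a spin structure on the ambient manifold. A framed knot $K$ defines a loop of frames. Put $q(K)=1$ if this loop lifts to a closed loop in the spin bundle, and $q(K)=0$ otherwise. On an embedded oriented surface, with curves given the surface framing, $q$ defines a quadratic form~\cite{Jo}:
\[
q(v+w)=q(v)+q(w)+v\cdot w\pmod2 .
\]
It vanishes on the boundary of a compressing disk. For a torus, $e_v\mapsto(-1)^{q(v)}$ is thus a character of the commutative algebra $\cT/\hbar$.

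\begin{Dfn}
Let $\partial Y$ consist of tori $T_1,\dots,T_n$, with quantum tori $\cT_i$. A \textit{state} of $Y$ consists of the following data.
\begin{enumerate}
\item An action of $\cT_1\otimes\dots\otimes\cT_n$ on $\cM_Y=\cO[[u_1,\dots,u_n]]$ which preserves the powers of the ideal $(\hbar,u_1,\dots,u_n)$.
\item Non-zero classes $c_i\in H^1(T_i;\oC)$, called the \textit{shapes}, such that $e_v\in\cT_i$ acts on $\cM_Y/\hbar$ as multiplication by a series
\[
(-1)^{q(v)}\bigl(1+c_i(v)u_i+\text{terms of degree}\geq2\bigr).
\]
\item A $\oK$-linear map $\psi_Y:\Sk_\oK(Y)\to\cM_Y[\hbar^{-1}]$ which commutes with the skein algebras of the $T_i$ and satisfies $\psi_Y(\emptyset)=1$.
\end{enumerate}
For $w\in\cM_Y$ we write $w(0)$ for its value at $\hbar=u_1=\dots=u_n=0$.
\end{Dfn}

\section{States of hyperbolic pieces}\label{sec:hyp}

In this section the interior of $Y$ is hyperbolic of finite volume, with $n\geq1$ cusps. The group $\SL_2(\oC)$ is the spin frame bundle of $\mathbb{H}^3$, so the spin structure determines a lift $\rho_Y:\pi_1Y\to\SL_2(\oC)$ of the holonomy. Along a closed horocycle, the translation-invariant frame lifts to a closed loop exactly when the lifted holonomy is unipotent. Hence
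\begin{equation}\label{eq:sign}
-\tr\rho_Y(v)=2(-1)^{q(v)}\qquad\text{for primitive }v\in H_1(T_i;\oZ),
\end{equation}
see also~\cite{MP2}. The sign of the trace is a homomorphism on $H_1(T_i;\oZ)$. We can therefore choose a basis $\mu_i,\lambda_i$ with $\tr\rho_Y(\mu_i)=2$. Put
\[
X_i=e_{\mu_i},\qquad L_i=e_{\lambda_i},\qquad s_i=X_i+X_i^{-1}+2 .
\]
We use Thurston's theorem in the following form~\cite{MP1}: the scheme $\cX(Y)$ is smooth of dimension $n$ at $\rho_Y$, and the traces of the $\mu_i$ are local coordinates.

\subsection{The completed skein module}
We recall that an inverse limit of finite-dimensional vector spaces is linearly compact, and that a continuous linear map between such spaces has closed image.

\begin{Prop}\label{prop:N}
There is a module $\cN$ over the skein algebras of the $T_i$, and a module map $\Sk_\cO(Y)\to\cN$, with the following properties.
\begin{enumerate}
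\item Modulo $\hbar$, it is the map from $\oC[\cX(Y)]$ to its completed local ring at $\rho_Y$.
\item $\cN=\varprojlim\cN/U_k$ for submodules $U_k$ of finite codimension. Their images in $\cN/\hbar$ are the powers of the maximal ideal.
\item $\cN$ is free of rank one over $\cO[[s_1,\dots,s_n]]$, generated by $\emptyset$.
\end{enumerate}
\end{Prop}
\begin{proof}
Choose a Heegaard splitting $Y=C\cup_\Sigma H$ of genus $g$, where $H$ is a handlebody and $C$ is a compression body containing $\partial Y$. Let $B$ be the skein algebra of $\Sigma$ over $\cO$. Then $\Sk_\cO(C)$ is a cyclic right $B$-module and $\Sk_\cO(H)$ is a cyclic left $B$-module. The handle sliding lemma~\cite{Pr} gives
\[
\Sk_\cO(Y)=\Sk_\cO(C)\otimes_B\Sk_\cO(H).
\]
The skein algebras of the $T_i$ act on $\Sk_\cO(C)$ by $B$-linear maps.

\textit{Completion.} Let $\fm\subset B$ be the preimage of the maximal ideal of $\rho_Y$ in $B/\hbar=\oC[\cX(\Sigma)]$. A hat will denote $\fm$-adic completion. The rings $B/\hbar^j$ are noetherian, and $\fm$ is generated by a centralizing sequence that begins with $\hbar$. So $\fm$ has the Artin--Rees property in these rings~\cite[Sec.~4.2]{MR}, and completion is exact on their finitely generated modules. For a finitely generated $B$-module $S$, it follows that
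\begin{equation}\label{eq:gr}
\hbar^j\widehat S/\hbar^{j+1}\widehat S=\bigl(\hbar^jS/\hbar^{j+1}S\bigr)^{\wedge}.
\end{equation}
Skein modules of thickened surfaces, and in particular of handlebodies, are free~\cite{Pr}. Thus $\widehat B$ and $\widehat\Sk(H)$ have no $\hbar$-torsion. The ring $\widehat B$ is noetherian, since it is $\hbar$-adically complete and $\widehat B/\hbar$ is noetherian.

\textit{Classical limits.} The representation $\rho_Y$ is irreducible on $\Sigma$, $H$ and $C$. The group $\pi_1C$ is the free product of $n$ copies of $\oZ^2$ and a free group of rank $g-n$. The scheme of commuting pairs in $\SL_2(\oC)$ is smooth of dimension $4$ at non-central pairs. So $\cX(\Sigma)$, $\cX(H)$ and $\cX(C)$ are smooth at $\rho_Y$, of dimensions $6g-6$, $3g-3$ and $3g-3+n$. The intersection $\cX(C)\cap\cX(H)=\cX(Y)$ is smooth of dimension $n$ there, hence transverse.

\textit{The module $\widehat\Sk(C)$ has no $\hbar$-torsion.} Multiplication by $\hbar^j$ maps $\oC[\cX(C)]$ onto $\hbar^j\Sk_\cO(C)/\hbar^{j+1}\Sk_\cO(C)$. Let $f$ lie in the kernel. Any Dehn filling of all the $T_i$ turns $C$ into a handlebody $H'$. Since $\Sk_\cO(H')$ is free, $f$ vanishes on $\cX(H')$.

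The union of these $\cX(H')$ is Zariski dense in $\cX(C)$. Indeed, diagonalizable pairs are dense among commuting pairs, and the characters of $\oZ^2$ that kill some primitive vector are dense in $(\oC^\times)^2$. So $f$ is nilpotent, and it is zero in the regular local ring at $\rho_Y$. The claim now follows from~\eqref{eq:gr}.

\textit{The tensor product.} Put $\cN=\widehat\Sk(C)\otimes_{\widehat B}\widehat\Sk(H)$. Property (1) is clear. Take a resolution $P_\bullet$ of $\widehat\Sk(H)$ by finitely generated free $\widehat B$-modules. The complex $\widehat\Sk(C)\otimes P_\bullet$ has no $\hbar$-torsion. Its reduction modulo $\hbar$ computes the Tor groups of the completed local rings of $\cX(C)$ and $\cX(H)$ over that of $\cX(\Sigma)$. By transversality $\mathrm{Tor}_1$ vanishes, so $\cN$ has no $\hbar$-torsion.

By linear compactness, $\cN$ is the quotient of $\widehat\Sk(C)$ by a closed subspace. This gives (2), with $U_k$ the image of $\widehat\Sk(C)\fm^k$. The commuting operators $s_i$ are nilpotent on each $\cN/U_k$, so $\cO[[s_1,\dots,s_n]]$ acts on $\cN$. The map $f\mapsto f\cdot\emptyset$ is an isomorphism modulo $\hbar$ by Thurston's theorem. Its source is $\hbar$-adically complete and its target is separated and torsion-free, so it is an isomorphism.
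\end{proof}

\subsection{Extension to the quantum torus}
The next lemma uses that $\rho_Y(\mu_i)$ is not the identity, although its trace is $2$. We drop the index $i$ and consider the invariant element
\[
\theta=(X+1)L+(X^{-1}+1)L^{-1}\in\sA_0\otimes\cO .
\]

\begin{Lemma}\label{lem:theta}
We have $\theta\cN\subset s\cN$.
\end{Lemma}
\begin{proof}
Let $Z=Y\cup V$ be the Dehn filling along $\mu$. Let $J\subset\sA_0\otimes\cO$ be the right ideal that annihilates the empty link of $V$. By~\eqref{eq:solid}, read for right modules, every $t\in J$ satisfies $(L-L^{-1})t\in(X+1)\cT$. Now
\[
\theta=(X+1)(L-L^{-1})+sL^{-1},\qquad s=X^{-1}(X+1)^2 .
\]
Hence $\theta t=st'$ with $t'\in\cT$. The element $t'$ is invariant because $\cT$ is a domain. So the map $\bar\theta:\cN\to\cN/s\cN$ induced by $\theta$ kills $J\cN$.

Let $\mathcal{K}$ be the kernel of the surjection $\Sk_\cO(Y)\to\Sk_\cO(Z)$. By Cor.~\ref{cor:glue}, each element of $\mathcal{K}$ is carried into $J\Sk_\cO(Y)$ by some power of $\hbar$. Since $\cN/s\cN$ has no $\hbar$-torsion, $\bar\theta$ kills the image of $\mathcal{K}$.

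Modulo $\hbar$, the image of $\mathcal{K}$ is the ideal of $\cX(Z)$ in $\oC[\cX(Y)]$. This ideal does not vanish at $\rho_Y$, because $\rho_Y$ is irreducible and $\rho_Y(\mu)\neq1$. So $\mathcal{K}$ maps onto $\cN/(U_k+\hbar\cN)$, and by Nakayama's lemma onto $\cN/U_k$. Thus $\mathcal{K}$ has dense image in $\cN$. As $\theta$ is continuous and $s\cN$ is closed, $\bar\theta=0$.
\end{proof}

Up to sign and conjugation, $\rho_Y$ sends $v\in H_1(T_i;\oZ)$ to the upper unipotent matrix with off-diagonal entry $c_i(v)$. We normalize by $c_i(\mu_i)=1$ and call $c_i$ the \textit{cusp class}.

\begin{Prop}\label{prop:hyp}
The manifold $Y$ has a state whose shapes are the cusp classes. For every link $K$ in $Y$ we have $\psi_Y(K)\in\cM_Y$ and $\psi_Y(K)(0)=\prod_j(-\tr\rho_Y(K_j))$.
\end{Prop}
\begin{proof}
Let $\cT'=\oK\otimes\cT_1\otimes\dots\otimes\cT_n$, with its action of $W=(\oZ/2)^n$, and put
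\[
\cM'=\cT'\otimes_{(\cT')^W}\cN[\hbar^{-1}].
\]
Then $(\cM')^W=\cN[\hbar^{-1}]$. The algebra $\cT'$ is simple and $W$ acts by outer automorphisms, so $\cT'\rtimes W$ is simple. Every non-zero module over it therefore has non-zero invariants.

The $\oK[X_1^{\pm1},\dots,X_n^{\pm1}]$-torsion of $\cM'$ is a $\cT'\rtimes W$-submodule. Its invariants are $\oK[s_1,\dots,s_n]$-torsion elements of $\cN[\hbar^{-1}]$, and these vanish. So $\cM'$ has no such torsion.

Put $\cM_Y=\cO[X_1^{\pm1},\dots,X_n^{\pm1}]\cdot\cN\subset\cM'$. It is the sum of the subspaces $\prod_{i\in I}(X_i-X_i^{-1})\,\cN$, for $I\subset\{1,\dots,n\}$. Each is a copy of $\cN$, and they lie in different isotypic components of $W$. Hence
\[
\cM_Y=\cO[X_1^{\pm1},\dots,X_n^{\pm1}]\otimes_{\cO[s_1,\dots,s_n]}\cN=\cO[[u_1,\dots,u_n]],
\]
where $X_i=-(1+u_i)$.

Let $w\in\cN$, drop the index $i$, and write $\theta w=sw'$ by Lem.~\ref{lem:theta}. Apply the identity
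\[
(X-X^{-1})L=\theta-(1+X^{-1})(L+L^{-1})
\]
to $w$ and cancel the factor $1+X^{-1}$. This gives
\[
(X-1)Lw=(1+X)w'-(L+L^{-1})w\in\cM_Y .
\]
The operator $X-1$ is invertible on $\cM_Y$ and injective on $\cM'$, so $Lw\in\cM_Y$. Applying the involution gives $L^{-1}w\in\cM_Y$. Each $L_i$ commutes with each $X_j$ up to a scalar congruent to $1$ modulo $\hbar$. So the $\cT_i$ preserve $\cM_Y$ and the powers of its maximal ideal. We take for $\psi_Y$ the map induced by $\Sk_\cO(Y)\to\cN\subset\cM_Y$.

It remains to compute the shapes. Modulo $\hbar$, the element $e_v\in\cT_i$ commutes with the $u_j$, so it is a multiplication operator. By~\eqref{eq:sign} it equals $(-1)^{q(v)}\exp\ell_v$, where $\ell_v$ has no constant term and is additive in $v$. For primitive $v$ we have $4\sinh^2\ell_v=(\tr v)^2-4$.

Near $\rho_Y$, the traceless part of the image of $v$ is a multiple of that of $\mu_i$, since the two commute. The ratio $\tau_v$ is a regular function with value $\pm c_i(v)$ at $\rho_Y$. Thus $\sinh^2\ell_v=\tau_v^2\sinh^2\ell_{\mu_i}$, and the linear term of $\ell_v$ is $\pm c_i(v)u_i$. Additivity, applied to $\mu_i$, $\lambda_i$ and $\mu_i+\lambda_i$, forces the sign $+$.
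\end{proof}

\section{States of Seifert pieces}\label{sec:Seifert}

Let $h$ be the regular fibre of a Seifert manifold, framed by the fibration, and put $\varepsilon=(-1)^{q(h)}$. For a vertical torus $T$ we consider the module
\[
E_T=\cT/\cT(e_h-\varepsilon).
\]
If $\gamma$ is a curve on $T$ meeting $h$ once and $X=e_\gamma$, then $E_T=\cO[X^{\pm1}]$, and $e_hX^j=\varepsilon A^{\pm2j}X^j$.

\subsection{A pair of pants times a circle}
Let $P$ be a pair of pants with boundary curves $\gamma_1,\gamma_2,\gamma_3$, and put $T_j=\gamma_j\times S^1$.

\begin{Lemma}\label{lem:pants}
There is a map $\Sk_\cO(P\times S^1)\to E_{T_1}\otimes E_{T_2}\otimes E_{T_3}$ which commutes with the three boundary skein algebras and sends $\emptyset$ to $1$.
\end{Lemma}
\begin{proof}
We first recall why $\emptyset$ generates $\Sk_\cO(P\times S^1)$ over the boundary algebras, cf.~\cite{DM}. By resolving double points we reduce to links whose projection to $P$ is embedded. The part of a link lying over a disk is a polynomial in the fibre. Fibres and curves lying over essential circles can be moved into a collar of the boundary.

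So we must show that an invariant element $t\in\cT_1\otimes\cT_2\otimes\cT_3$ with $t\cdot\emptyset=0$ also kills $1\in E_{T_1}\otimes E_{T_2}\otimes E_{T_3}$. Write
\[
t=\sum_{r,j,k}X_1^rX_2^jX_3^k\,p_{rjk}(z_1,z_2,z_3),
\]
where $X_i=e_{\gamma_i}$, $z_i=e_h\in\cT_i$, and the $p_{rjk}$ are Laurent polynomials.

Filling $\gamma_2$ and $\gamma_3$ with disks turns $P\times S^1$ into a solid torus $V$ with core $h$. Each skein in $P\times S^1$ thus gives a bilinear map $\Sk_\cO(V)\times\Sk_\cO(V)\to\Sk_\cO(V)$. By~\eqref{eq:solid}, we identify $\Sk_\cO(V)$ with the Laurent polynomials satisfying $f(z^{-1})=-f(z)$. The empty link gives the map
\[
(f,g)\mapsto fg/(z-z^{-1}).
\]
Let $\sigma f(z)=f(A^2z)$. With suitable orientations of the $\gamma_i$, the skein $t\cdot\emptyset$ gives the map
\[
(f,g)\mapsto\sum_{r,j,k}(-1)^{r+j+k}\,\sigma^r\Bigl(\frac{p_{rjk}(z,z,z)}{z-z^{-1}}\Bigr)\,\sigma^{r+j}f\cdot\sigma^{r+k}g .
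\]

This map is zero. The maps $f\mapsto\sigma^af$ are linearly independent over $\oK(z)$, as one sees by interpolation at a generic value of $z$. So the coefficient of each product $\sigma^af\cdot\sigma^bg$ vanishes. In that coefficient, only the term with index $r$ can have a pole at $z=\varepsilon A^{-2r}$. Hence $p_{rjk}(\varepsilon,\varepsilon,\varepsilon)=0$ for all $r,j,k$, which says that $t\cdot1=0$.
\end{proof}

\subsection{Planar bases}
Let $Y$ be a Seifert manifold whose base is orientable of genus zero. We call the cone points and the boundary circles of the base \textit{special}, and we assign to a boundary circle the order $\infty$. Assume that there are at least three special points. Then separating vertical tori cut $Y$ into copies of $P\times S^1$ and solid tori around the singular fibres.

\begin{Prop}\label{prop:Seifert}
The manifold $Y$ has a state whose shapes vanish on $h$, and which has the following properties for complex polynomials $f$.
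\begin{enumerate}
\item If there are at least four special points, there is a knot $\gamma$ such that $\psi_Y(f(\gamma))$ is the constant term of $f(X+X^{-1})$.
\item Suppose that there are three special points, of orders $a_1,a_2,a_3$. Let $\gamma$ be the link $\partial P$, pushed into $P$. Then $\psi_Y(f(\gamma))\in\cM_Y$ and
\[
\psi_Y(f(\gamma))(0)=f(\xi_1,\xi_2,\xi_3),\qquad\xi_j=2(-1)^{q(\gamma_j)}\cos(\pi/a_j).
\]
\end{enumerate}
\end{Prop}
\begin{proof}
We use Lem.~\ref{lem:pants} on each $P\times S^1$ and~\eqref{eq:solid} on each solid torus. By Cor.~\ref{cor:glue}, it remains to choose a $D_v$-invariant functional on each interior torus $T$.

Suppose that $T$ lies between two copies of $P\times S^1$. Choose a curve $\gamma\subset T$ meeting $h$ once and use $X=e_\gamma$ on both sides. The operator $D_\gamma$ sends $X^j\otimes X^k$ to $X^{j+1}\otimes X^{k-1}$, and $D_h$ multiplies it by $A^{\pm2(j+k)}$. So $X^j\otimes X^k\mapsto\delta_{j+k,0}$ is invariant.

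Suppose that $T$ bounds a solid torus with meridian $m$ and longitude $l$, and let $a=|m\cdot h|\geq2$. Define a character of $\cT/\hbar$ by
\[
\chi(e_v)=(-1)^{q(v)}\exp\Bigl(\pi\mathrm{i}\,\frac{v\cdot h}{m\cdot h}\Bigr).
\]
Then $\chi(e_h)=\varepsilon$, and $\chi(e_m)=-1$ because $q(m)=0$. So $\chi\otimes\chi$ is an invariant functional on the reduction modulo $\hbar$ of $E_T\otimes\bigl(\cT/\cT(e_m+1)\bigr)$. The $D_v$ permute the monomial basis of this module freely, up to units, with $a$ orbits. The coinvariants are therefore free over $\cO$, and $\chi\otimes\chi$ lifts to an invariant $\cO$-valued functional. Its value on $1\otimes(e_l-e_{-l})$ is a unit, since $l\cdot h$ is prime to $a$. For a curve $\gamma\subset T$ meeting $h$ once, we have $\chi(e_\gamma+e_{-\gamma})=2(-1)^{q(\gamma)}\cos(\pi/a)$.

We obtain a map from $\Sk_\oK(Y)$ to $\oK\otimes\bigotimes_{T\subset\partial Y}E_T$. It sends $\emptyset$ to a unit of $\cO$, which we normalize to $1$. Let $\cM_Y$ be the completion of $\bigotimes_{T\subset\partial Y}E_T$ in the variables $u$ defined by $X=(-1)^{q(\gamma)}(1+u)$. This is a state with $c(\gamma)=1$ and $c(h)=0$ on each boundary torus. Properties (1) and (2) follow from the two choices of functional.
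\end{proof}

\section{Fusion of states and finite generation}\label{sec:fusion}

\subsection{The decomposition}\label{sec:dec}
We call the orientable twisted $I$-bundle over the Klein bottle the \textit{Klein piece}. It fibres over the M\"obius band and, with a different fibre, over the disk with two cone points of order $2$.

Let $M$ be an irreducible rational homology sphere that contains an incompressible torus and is not a union of two Klein pieces. Every torus in $M$ separates. Hence the base of each Seifert piece in the JSJ decomposition is a sphere or a projective plane, with some disks removed. In the projective case we cut off the Klein piece lying over a M\"obius band, unless it is already the whole piece. We fibre every Klein piece over the disk.

We obtain a family of tori such that each piece is either hyperbolic with cusps or a Seifert manifold as in Prop.~\ref{prop:Seifert}, and adjacent Seifert pieces have different fibres. If the family is empty, then $M$ fibres over the sphere with at least four cone points.

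Fix a spin structure on $M$, and give each piece the state of Prop.~\ref{prop:hyp} or Prop.~\ref{prop:Seifert}. Each torus of the family then carries two shapes $c^+$ and $c^-$, and \textit{they are not proportional}. Indeed, a cusp class embeds $H_1(T;\oZ)$ as a lattice in $\oC$, and the cusp classes of the two sides induce opposite orientations of $T$. The shape of a Seifert side has a kernel, which is spanned by the fibre.

\begin{Prop}\label{prop:phi}
There is a linear functional $\varphi:\Sk_\oK(M)\to\oK$ with the following property. If $w_Y$ are skeins in the pieces with $\psi_Y(w_Y)\in\cM_Y$, then their union $w$ satisfies
\[
\varphi(w)\in\cO,\qquad\varphi(w)\equiv\textstyle\prod_Y\psi_Y(w_Y)(0)\pmod\hbar .
\]
\end{Prop}
\begin{proof}
Let $\cM$ be the completed tensor product of the $\cM_Y$. It is a power series module over $\cO$ with two variables $u^+,u^-$ for each torus. Let $v$ run over a basis of $H_1(T;\oZ)$, for each torus $T$. The operators $D_v-1$ on $\cM$ commute. Modulo $\hbar$ they are multiplications by series without constant term, because the signs $(-1)^{q(v)}$ of the two sides agree. The linear terms are
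\[
c^+(v)u^+-c^-(v)u^- .
\]
Since $c^+$ and $c^-$ are not proportional, these series form a regular system of parameters of $\cM/\hbar$.

The Koszul complex of the operators $D_v-1$ has no $\hbar$-torsion, and its reduction modulo $\hbar$ is thus a resolution of $\oC$. So the module of coinvariants of $\cM$ has no $\hbar$-torsion and has one-dimensional reduction. Its $\hbar$-adic completion is $\cO$. This gives an invariant functional $\cM\to\cO$ which lifts evaluation at the origin. We compose it with $\bigotimes\psi_Y$ and apply Cor.~\ref{cor:glue}.
\end{proof}

\subsection{Divisible skeins}

\begin{Lemma}\label{lem:div}
Let $K$ be a framed link in a closed manifold $M$. Let $f$ be a complex polynomial such that $f(-\tr\rho(K_1),\dots,-\tr\rho(K_r))=0$ for all $\rho:\pi_1M\to\SL_2(\oC)$. Then for every $n$ there is $k$ with $f^k(K)\in\hbar^n\Sk_\cO(M)$.
\end{Lemma}
\begin{proof}
Put $K$ in the $1$-skeleton of a triangulation. Push it along its framing onto the boundary $\Sigma$ of a neighbourhood of the $1$-skeleton. Let $B$ be the skein algebra of the Heegaard surface $\Sigma$ over $\cO$. Then
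\[
\Sk_\cO(M)=B/(J_1+J_2)
\]
for a right ideal $J_1$ and a left ideal $J_2$, and $f^k(K)$ is the $k$th power of $f(K)\in B$.

As $B/\hbar$ is commutative, $\fa=J_1+J_2+\hbar B$ is a two-sided ideal, with quotient $\oC[\cX(M)]$. By the Nullstellensatz, a power of $f(K)$ lies in $\fa$. For $t\in\fa^{k-1}$ and $j_1+j_2+\hbar b\in\fa$ we have
\[
(j_1+j_2+\hbar b)t=j_1t+tj_2+[j_2,t]+\hbar bt .
\]
The Leibniz rule gives $[j_2,t]\in\hbar\fa^{k-2}$. Hence $\fa^k\subset J_1+J_2+\hbar\fa^{k-2}$, and by induction $\fa^{2n}$ maps into $\hbar^n\Sk_\cO(M)$.
\end{proof}

\begin{Thm}\label{thm:poles}
Let $M$ be as in Sec.~\ref{sec:dec}, and suppose that it has finitely many $\SL_2(\oC)$-characters. Then the values of $\varphi$ on links have poles of unbounded order at $\hbar=0$.
\end{Thm}
\begin{proof}
It suffices to find $K$ and $f$ as in Lem.~\ref{lem:div} such that $\varphi(f^k(K))$ is a unit of $\cO$ for all $k$. Indeed, if $f^k(K)=\hbar^nw$ with $w\in\Sk_\cO(M)$, then $\varphi(w)$ has a pole of order $n$.

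\textit{Case 1: some Seifert piece has at least four special points.} Let $K=\gamma$ be the knot of Prop.~\ref{prop:Seifert}(1). Its trace takes finitely many values, so some non-zero $f$ satisfies the hypothesis of Lem.~\ref{lem:div}. After multiplying $f$ by its complex conjugate, we have $f\geq0$ on the real line. Then
\[
\varphi(f^k(K))\equiv\frac1{2\pi}\int_0^{2\pi}f(2\cos x)^k\,dx\pmod\hbar,
\]
and the integral is positive.

\textit{Case 2: every Seifert piece has three special points.} The family of tori is then non-empty. Choose a torus $T$ in it. The two adjacent pieces are not both Klein pieces. We choose a link in each of them. In a hyperbolic piece we take finitely many knots whose traces generate the character ring. In a Seifert piece we take the link $\gamma$ of Prop.~\ref{prop:Seifert}(2).

Let $K$ be the union of the two links. By Props.~\ref{prop:hyp}, \ref{prop:Seifert} and~\ref{prop:phi}, there is a point $\xi\in\oC^r$ such that $\varphi(f(K))\equiv f(\xi)$ for every polynomial $f$. We claim that no representation $\rho$ of $\pi_1M$ has $-\tr\rho(K_j)=\xi_j$ for all $j$. Suppose that $\rho$ is such a representation, and consider one side $Y$ of $T$.

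If $Y$ is hyperbolic, then $\rho|_Y$ is conjugate to $\rho_Y$. So $\rho|_T$ is unipotent up to sign, with a non-zero translation class proportional to the shape of $Y$.

If $Y$ is Seifert, number the curves so that $\gamma_3\subset T$, and put $t_j=\tr\rho(\gamma_j)$. Since $q$ is a quadratic form on $P$, the sum $q(\gamma_1)+q(\gamma_2)+q(\gamma_3)$ is even. Therefore
\[
t_1^2+t_2^2+t_3^2-t_1t_2t_3-4=4\bigl(\cos(\pi/a_1)+\cos(\pi/a_2)\bigr)^2 .
\]
Unless $Y$ is a Klein piece, this is non-zero, which means that $\rho$ is irreducible on $\pi_1P$. Then $\rho(h)$ is central, while $\rho(\gamma_3)$ is non-central of trace $\pm2$. We reach the same conclusion as in the hyperbolic case.

If $Y$ is a Klein piece, the other side shows that $\rho|_T$ is unipotent up to sign, with non-zero translation class. The matrix $\rho(h)$ commutes with $\rho(\gamma_1)$, which has trace $0$ and hence distinct eigenvalues. So $\rho(h)$ is central, and the translation class is again proportional to the shape of $Y$.

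In all cases $c^+$ and $c^-$ would be proportional, which is false. This proves the claim. As $M$ has finitely many characters, some $f$ satisfies the hypothesis of Lem.~\ref{lem:div} and has $f(\xi)=1$.
\end{proof}

\subsection{The remaining manifolds}
The manifolds excluded from Thm.~\ref{thm:poles} are handled by classical traces. The next lemma is a variant in characteristic $2$ of a known argument, cf.~\cite{Four}.

\begin{Lemma}\label{lem:classical}
Let $M$ be closed with $\Sk(M)$ finitely generated. Then $M$ is an irreducible rational homology sphere with finitely many $\SL_2(\oC)$-characters, and it is not a union of two Klein pieces.
\end{Lemma}
\begin{proof}
The ring $\oC[\cX(M)]$ is finite-dimensional, so $\cX(M)$ and $H_1(M;\oZ)$ are finite. For any $\SL_2$-representation over a commutative ring, the traces generate a quotient of $\Sk(M)/(A+1)$. They are therefore integral over $\oZ$.

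It follows that $\pi_1M$ has no quotient $G_1*G_2$ in which both factors have non-trivial homomorphisms to $\SL_2(\overline{\mathbb{F}}_2)$. Otherwise, conjugate these so that some $a\in G_1$ and $b\in G_2$ have non-zero lower left entries. Then conjugate the second homomorphism by the upper unipotent matrix with indeterminate entry $x$. The trace of $ab$ has degree $2$ in $x$, so it is not integral.

The group of a union of two Klein pieces maps onto $\oZ/2*\oZ/2$, so this case is excluded. If $M$ is reducible, then $M=M_1\#M_2$ with $M_i\neq S^3$. It remains to find a non-trivial homomorphism from each $\pi_1M_i$ to $\SL_2(\overline{\mathbb{F}}_2)$.

If $H_1(M_i;\oZ)\neq0$, we use a quotient of prime order. Otherwise $\pi_1M_i$ has an irreducible representation in $\SL_2(\oC)$, by Zentner's theorem~\cite{Ze}. Its traces are algebraic integers. So it is defined over a number field and preserves a lattice at a place above $2$. The congruence kernel at that place is a pro-$2$ group, and $\pi_1M_i$ is perfect. Hence the reduction is non-trivial.
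\end{proof}

A finitely generated $R$-submodule of $\oK$ has poles of bounded order. Combining Lem.~\ref{lem:classical} with Thm.~\ref{thm:poles}, we therefore arrive at our main result.

\begin{Thm}\label{thm:main}
Let $M$ be a closed oriented $3$-manifold which contains an incompressible torus or is reducible. Then $\Sk(M)$ is not finitely generated over $\oZ[A^{\pm1}]$.
\end{Thm}

\begin{Cor}\label{cor:nonhyp}
Let $M$ be a closed oriented $3$-manifold which is not hyperbolic. Then $\Sk(M)$ is finitely generated over $\oZ[A^{\pm1}]$ if and only if $M$ is irreducible and non-Haken.
\end{Cor}
\begin{proof}
By geometrization, $M$ is reducible, contains an incompressible torus, or is Seifert fibred. In the first two cases both conditions fail, by Thm.~\ref{thm:main}. For Seifert manifolds the equivalence is the main theorem of~\cite{DKS2}.
\end{proof}

\section{Outlook: completions and higher genus}\label{sec:outlook}

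For the manifolds of Thm.~\ref{thm:poles}, finite generation fails even modulo torsion, because $\varphi$ takes values in a field. The rank of $\Sk(M)$ is finite~\cite{GJS}. So none of these skein modules is a direct sum of a free module and a torsion module.

For the same manifolds, the $\hbar$-adic completion of $\Sk_\cO(M)$ is finitely generated over $\cO$, so $\varphi$ does not factor through it. Passing to the completion thus strictly lowers the rank. It is the completed generic skein module that Gunningham and Safronov identify with sheaf-theoretic Floer homology~\cite{GuS}.

In the hyperbolic case of~\eqref{conj}, essential surfaces have genus at least two. A direct adaptation of our argument would start from irreducible representations of the two sides of a surface which are reducible on the surface and have the same character there. For tori, geometrization supplies them. We know of no such source in higher genus, and we make no claim about that case.

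\appendix
\section{Fusion of states: an example}\label{app}

Let $M$ be the union of two trefoil exteriors, with the meridian of each glued to the regular fibre of the other. Its first homology is cyclic of order $p=35$ or $37$, depending on the orientations, and all its $\SL_2(\oC)$-representations are abelian~\cite{Mo}. Both pieces have $(a_1,a_2,a_3)=(2,3,\infty)$.

Let $\gamma_1$ be the curve at the cone point of order $2$ in one of the pieces. The polynomial
\[
f(t)=\prod_{\omega^p=1}(t+\omega+\omega^{-1})
\]
vanishes at $-\tr\rho(\gamma_1)$ for every representation $\rho$. By Lem.~\ref{lem:div}, the skeins $f^k(\gamma_1)$ are divisible by arbitrarily high powers of $\hbar$. On the other hand, Prop.~\ref{prop:Seifert} gives $\xi_1=0$, and so
\[
\varphi(f^k(\gamma_1))\equiv f(0)^k=2^k\pmod\hbar .
\]
Here the cables of a single knot already show that $\Sk(M)$ is not finitely generated.

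\end{document}
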